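\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\1{\mathbf{1}}
\def\T{\mathcal{T}}
\def\oD{\overline{D}}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\gen}{gen}
\newcommand{\lmdim}{\underline{\mdim}_{\mathrm M}}

\title{Finite topological entropy can always be lowered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a countably infinite amenable group, and let $\pi: X\to Y$ be a factor map between actions of $G$ on compact metrizable spaces. We show that if $X$ has finite topological entropy, then every number in $[h(Y),h(X)]$ is the entropy of an intermediate factor. No assumption on dimension, freeness, or markers is needed. This answers a question going back to Shub and Weiss. More generally, we show that factors of small entropy separate the points of $X$ if and only if $X$ has zero lower metric mean dimension for some metric. This condition cannot be relaxed to zero mean dimension: we construct a nontrivial $\Z$-system of zero mean dimension whose nontrivial factors all have infinite entropy. The example disproves two conjectures of Gutman, Lindenstrauss, and Tsukamoto.
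\end{abstract}

\maketitle

\section{Introduction}

Shub and Weiss \cite{SW} asked when the topological entropy of a dynamical system can be lowered by passing to a nontrivial factor. We study this question for $G$-systems, meaning actions by homeomorphisms of a countably infinite amenable group $G$ on compact metrizable spaces. Given a factor map $\pi:X\to Y$, we call $Z$ an \emph{intermediate factor} if $\pi$ is a composition of factor maps $X\to Z\to Y$, and we write $\mathcal H^\pi(X,Y)$ for the set of entropies of intermediate factors. This set lies in $[h(Y),h(X)]$, and the problem is to decide when it is the whole interval.

Lindenstrauss \cite{L95} proved that it is the whole interval for finite-dimensional $\Z$-systems, and he showed that this can fail for systems of infinite entropy. He later treated $\Z$-systems of zero mean dimension with an infinite minimal factor \cite{L99}. McGoff and Pavlov \cite{MP} obtained the whole interval for zero-dimensional systems over arbitrary $G$, along with a density theorem for subshift factors. They record as open the question of whether every system of finite positive entropy has a nontrivial factor of smaller entropy.

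The usual route to factors of small entropy is the small boundary property. It follows from zero mean dimension when the system has the marker property; see Gutman, Lindenstrauss, and Tsukamoto \cite{GLT} for $\Z^k$, and Naryshkin \cite{Nar} and the references there for amenable groups. This route is not available in general. Combining work of Dranishnikov and Levin \cite{DL} and of Meyerovitch \cite{Mey}, one finds that even a free $\Z$-action of zero entropy may lack the small boundary property.

Our first result settles the finite entropy case. Throughout the paper, $G$ is any countably infinite amenable group.

\begin{thm}\label{Thm:Finite}
Let $\pi:X\to Y$ be a factor map between $G$-systems with $h(X)<\infty$. Then $\mathcal H^\pi(X,Y)=[h(Y),h(X)]$.
\end{thm}

Theorem \ref{Thm:Finite} follows from a characterization that also covers infinite entropy. Call a closed subset of $X$ \emph{thin} if it is null for every ergodic invariant measure of positive entropy. Say that $X$ has the \emph{thin boundary property} if its topology has a basis of open sets with thin boundaries.

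\begin{thm}\label{Thm:Equiv}
For a $G$-system $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] Some compatible metric $d$ satisfies $\lmdim(X,d)=0$.
\item[(b)] $X$ has the thin boundary property.
\item[(c)] For every $\epsilon>0$, the factors of entropy less than $\epsilon$ separate the points of $X$.
\item[(d)] $X$ is an inverse limit of $G$-systems of finite entropy.
\end{enumerate}
If these conditions hold, then $\mathcal H^\pi(X,Y)=[h(Y),h(X)]$ for every factor map $\pi:X\to Y$.
\end{thm}

Condition (b) holds for systems with the small boundary property, and for all finite-dimensional $G$-systems (Proposition \ref{Prop:FinDim}). So all of the classes of systems mentioned above for which the whole interval was known are covered.

It is natural to hope that (a) can be weakened to zero mean dimension. Indeed, it is conjectured in \cite[Section 1.3]{GLT} that $\mdim(X)=0$ always implies (d), and that every system has a metric with $\lmdim(X,d)=\mdim(X)$. See also \cite[Section 1.4]{LT} and the recent discussion in \cite{GPW}. Our last result shows that both conjectures are false, and that the conclusion about entropies fails as well.

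\begin{thm}\label{Thm:Example}
There is a nontrivial $\Z$-system $X$ with $\mdim(X)=0$ such that $\lmdim(Z,d)>0$ for every nontrivial factor $Z$ of $X$ and every compatible metric $d$ on $Z$. In particular, the set of entropies of factors of $X$ is $\{0,\infty\}$.
\end{thm}

The main step in Theorem \ref{Thm:Equiv} is the implication from (a) to (b). We perturb a function so that each of its zeros predicts many distant values along the orbit. If a measure of positive entropy charged the zero set, these predictions would cost a definite amount of entropy at each of many scales, which is more than is available.

Section \ref{Sect:Background} fixes notation. Sections \ref{Sect:Thin} and \ref{Sect:Round} construct thin boundaries and develop the tools for using them, and Section \ref{Sect:Main} proves Theorems \ref{Thm:Finite} and \ref{Thm:Equiv}. Section \ref{Sect:Genus} contains the topological input for Theorem \ref{Thm:Example}, which is proved in Section \ref{Sect:Example}.

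\section{Background and notation}\label{Sect:Background}

\subsection{Countable amenable groups}
A finite set $F\subset G$ is \emph{$(K,\delta)$-invariant} if $|KF\,\triangle\,F|<\delta|F|$. We fix a F{\o}lner sequence $(F_n)$. A \emph{tiling} is a partition of $G$ into finite sets, called tiles, each of which is a right translate of one of finitely many shapes. We fix tilings as in the following theorem.

\begin{thm}[{\cite[Theorem 5.2]{DHZ}}]
There are tilings $\T_1,\T_2,\dots$ of $G$ such that each tile of $\T_{k+1}$ is a union of tiles of $\T_k$, and such that for every finite nonempty $K$ and every $\delta>0$, all tiles of $\T_k$ are $(K,\delta)$-invariant once $k$ is large.
\end{thm}

The set $E_k=\bigcup_{A\in\T_k}AA^{-1}$ is finite, and the tile of $\T_k$ containing $g$ lies in $E_kg$.

\subsection{Topological entropy and mean dimension}
We write the action as $(g,x)\mapsto gx$, and logarithms are natural. For a compatible metric $d$, let $d_F(x,x')=\max_{g\in F}d(gx,gx')$. Let $N(X,d_F,r)$ be the least number of sets of $d_F$-diameter less than $r$ that cover $X$. By the Ornstein--Weiss lemma \cite[Appendix]{LW}, the quantity $|F|^{-1}\log N(X,d_F,r)$ tends to a limit $h(X,d,r)$ as $F$ becomes more invariant. The topological entropy and the lower metric mean dimension are
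\[
h(X)=\sup_{r>0}h(X,d,r),\qquad \lmdim(X,d)=\liminf_{r\to0}\frac{h(X,d,r)}{\log(1/r)}.
\]
We use the standard facts that entropy does not increase under factor maps, that a closed invariant subset of $X\times X'$ has entropy at most $h(X)+h(X')$, and that $h(\varprojlim Z_n)=\lim h(Z_n)$; see \cite[Section 2]{MP}.

Let $\mathrm{Widim}_r(X,d_F)$ be the least dimension of a finite simplicial complex that receives a continuous map from $X$ whose fibers have $d_F$-diameter less than $r$. The mean dimension is $\mdim(X)=\sup_r\lim_n \mathrm{Widim}_r(X,d_{F_n})/|F_n|$.

\subsection{Measure entropy}
For a function $f$ on $X$ and a finite set $F\subset G$, put $f_F(x)=(f(gx))_{g\in F}$. Given an invariant probability measure $\mu$, we regard finite-valued Borel functions as random variables, with Shannon entropy $H$ and mutual information $I$. For such a function $a$, let $h_\mu(a)=\lim_n H(a_{F_n})/|F_n|$. We need three standard facts \cite{DFR,KL,Kie}.
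\begin{itemize}
\item $H(a_F)\ge h_\mu(a)|F|$ for every finite set $F$.
\item $h_\mu(a)$ is the average of $h_\nu(a)$ over the ergodic components $\nu$ of $\mu$.
\item (Shannon--McMillan) Let $\iota_F(x)=-\log\mu\{x':a_F(x')=a_F(x)\}$. If $\mu$ is ergodic, then $\iota_F/|F|\to h_\mu(a)$ in $L^1(\mu)$ as $F$ becomes more invariant.
\end{itemize}

Translates, closed subsets, and finite unions of thin sets are thin. Single points are thin, since a measure on a finite orbit has zero entropy.

\subsection{Complexity of functions}
Give $\R^F$ the norm $\|y\|_F=|F|^{-1}\sum_g|y_g|$. For a bounded function $f:X\to\R$ and $\eta\ge0$, let $N(f,F,\eta)$ be the least number of closed $\eta$-balls needed to cover $f_F(X)$. Define
\[
h(f,\eta)=\limsup_n\frac{\log N(f,F_n,\eta)}{|F_n|},\qquad \oD(f)=\limsup_n\,\sup_x\|f_{F_n}(x)\|_{F_n}.
\]
If $f$ is continuous, then $\oD(f)\le\max_\mu\int|f|\,d\mu$, the maximum being over invariant measures. This holds because limits of empirical measures along $(F_n)$ are invariant.

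For $0<\kappa\le1/2$, put $\Delta(\kappa,M)=-\kappa\log\kappa-(1-\kappa)\log(1-\kappa)+\kappa\log M$. Over an alphabet of at most $M$ symbols, at most $e^{\Delta(\kappa,M)|F|}$ words differ from a given word in at most $\kappa|F|$ places.

For $f\in C(X,[0,1])$, let $X_f\subset[0,1]^G$ be the factor $\{(f(gx))_{g\in G}:x\in X\}$.

\begin{lemma}\label{Lemma:Xf}
We have $h(X_f)\le\sup_{\eta>0}h(f,\eta)$.
\end{lemma}
\begin{proof}
The entropy $h(X_f)$ is the supremum over $r$ of the growth rates of the $r$-covering numbers of $f_{F_n}(X)$ in the supremum norm. Two words at $\|\cdot\|_F$-distance at most $\kappa r$ differ by more than $r$ in at most $\kappa|F|$ places. Correcting those places with points of $r\Z\cap[0,1]$ bounds the growth rate by $h(f,\kappa r)+\Delta(\kappa,1+1/r)$. Now let $\kappa\to0$.
\end{proof}

We also need a measure of complexity that behaves well under averaging. With $(\gamma_g)_{g\in G}$ independent standard Gaussian variables, define the \emph{width}
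\[
w(f)=\limsup_n\frac1{|F_n|}\,\mathbb E\sup_{x\in X}\sum_{g\in F_n}\gamma_gf(gx).
\]
This is a seminorm on the bounded functions.

\begin{lemma}\label{Lemma:Width}
Let $f$ be bounded and let $F\subset G$ be finite and nonempty.
\begin{enumerate}
\item $w(f)\le(\|f\|_\infty\oD(f))^{1/2}\le\|f\|_\infty$.
\item $h(f,\eta)\le C_0\,w(f)^2/\eta^2$ for $\eta>0$, where $C_0$ is an absolute constant.
\item Suppose that $\Phi$ maps $X$ into the convex hull of a finite set $\mathcal C\subset[0,1]^F$, and let $v(x)=|F|^{-1}\sum_{g\in F}\Phi(g^{-1}x)_g$. Then $w(v)\le(2\log|\mathcal C|/|F|)^{1/2}$.
\item If $\chi:X\to[0,1]$, then $|F|^{-1}\sum_{g\in F}\chi\circ g^{-1}$ has width at most $(2/|F|)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is the Cauchy--Schwarz inequality. Part (2) follows from Sudakov's inequality \cite[Theorem 3.18]{LedT}, which states that a bounded set $Y\subset\R^F$ is covered by $\exp\bigl(C_0(\mathbb E\sup_{y\in Y}\langle\gamma,y\rangle)^2/r^2\bigr)$ Euclidean balls of radius $r$. We take $r=\eta|F|^{1/2}$.

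For (3), regrouping the terms gives
\[
\sum_{g\in F_n}\gamma_gv(gx)\le\frac1{|F|}\sum_{s\in F^{-1}F_n}\ \max_{y\in\mathcal C}\sum_{g\in F,\ gs\in F_n}\gamma_{gs}y_g .
\]
Each inner sum is a centered Gaussian variable of variance at most $|F|$. So each maximum has expectation at most $(2|F|\log|\mathcal C|)^{1/2}$, and (3) follows because $|F^{-1}F_n|/|F_n|\to1$. Part (4) is the case in which $\mathcal C$ consists of the constant words $0$ and $1$.
\end{proof}

\section{Thin boundaries}\label{Sect:Thin}

In this section we show that (a) implies (b). Fix a compatible metric $d$ and a countable dense set $\mathcal L\subset C(X)$ of Lipschitz functions. Write $[\phi]=\lfloor\phi+1/2\rfloor$.

\begin{defn}
Let $\phi\in\mathcal L$ and let $V\subset G$ be finite. A \emph{prediction of $\phi$ on $V$} is a finite-valued Borel map $\xi$ that assigns to each $x\in X$ a set $J\subset V$ and a word $y\in\R^J$ such that $|y_g-\phi(gx)|<1/4$ for all $g\in J$.

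For $k,C\in\N$ and $\rho>0$, let $\mathcal K(\phi,k,C,\rho)$ be the set of invariant measures $\mu$ such that
\begin{equation}\label{Eqn:Predict}
\int|J|\,d\mu\le\rho|V|+C\,I(\xi;[\phi]_V)
\end{equation}
whenever $V$ is a finite union of tiles of $\T_k$ and $\xi$ is a prediction of $\phi$ on $V$.
\end{defn}

\begin{lemma}\label{Lemma:Unpredictable}
Let $\mu$ be ergodic with positive entropy, and let $\rho>0$. Then $\mu\in\mathcal K(\phi,k,C,\rho)$ for some $\phi\in\mathcal L$ and $k,C\in\N$.
\end{lemma}
\begin{proof}
Choose a finite-valued Borel function $a$ with $\delta=h_\mu(a)>0$, and let $\kappa=\rho\delta/3$. By the Shannon--McMillan theorem, there is $k$ such that $\int\bigl|\iota_A-\delta|A|\bigr|\,d\mu\le\kappa|A|$ for all $A\in\T_k$. Let $q$ be an encoding of $a_{E_k}$ by positive integers. Then $q(gx)$ determines $a_A(x)$, where $A\in\T_k$ is the tile containing $g$.

For $\phi\in\mathcal L$, set $b(x)=0$ if $|\phi(x)-q(x)|<1/4$, and $b(x)=q(x)$ otherwise. By Lusin's theorem we can choose $\phi$ so that $H(b)\le\kappa$. The value $q(x)$ is determined by $b(x)$ together with $[\phi](x)$. It is also determined by $b(x)$ together with any number at distance less than $1/4$ from $\phi(x)$.

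Let $V$ and $\xi$ be as in the definition, and let $A\subset V$ be a tile of $\T_k$. On the atoms of $(\xi,b_V)$ where $J$ meets $A$, the word $a_A$ is constant. On the other atoms, Gibbs' inequality bounds the conditional entropy of $a_A$ by the conditional mean of $\iota_A$. Hence
\[
H(a_A\mid\xi,b_V)\le\int_{\{J\cap A=\varnothing\}}\iota_A\,d\mu\le\delta|A|\,\mu(J\cap A=\varnothing)+\kappa|A|.
\]
Summing over tiles gives $H(a_V\mid\xi,b_V)\le\delta(|V|-\int|J|\,d\mu)+\kappa|V|$. On the other hand, $H(a_V)\ge\delta|V|$, and $a_V$ is a function of $([\phi]_V,b_V)$. Therefore
\[
\delta\int|J|\,d\mu-\kappa|V|\le I(\xi,b_V;a_V)\le I(\xi;[\phi]_V)+2H(b_V)\le I(\xi;[\phi]_V)+2\kappa|V|.
\]
This is (\ref{Eqn:Predict}) for any integer $C\ge1/\delta$.
\end{proof}

The pigeonhole argument in the next proof is similar in spirit to Tao's entropy decrement argument \cite{Tao}.

\begin{lemma}\label{Lemma:Perturb}
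Suppose that $\lmdim(X,d)=0$, and let $\mathcal K=\mathcal K(\phi,k,C,\rho)$ with $\rho\le1/4$. Let $\mathcal O$ be the set of $f\in C(X)$ for which there is $\theta>0$ with $\mu(|f|\le\theta)\le9\rho$ for all $\mu\in\mathcal K$. Then $\mathcal O$ is open and dense.
\end{lemma}
\begin{proof}
Openness is clear. Let $f$ be Lipschitz, and let $L>0$ be a Lipschitz constant for both $f$ and $\phi$. Take any $\lambda\in(0,1/2)$ with $2\lambda\|\phi\|_\infty\le1/16$. We will find an element of $\mathcal O$ within $2\lambda\|\phi\|_\infty$ of $f$, which proves density.

For $m\in\N$, put $\theta=\lambda^m/16$ and $M=h(X,d,\theta/L)+4$. Since $h(X,d,r)$ is monotone in $r$, the hypothesis gives $\liminf_m M/m=0$. Fix $m$ with $8CM/m\le\rho$.

Choose $k_0\ge k$ so that $\log N(X,d_A,\theta/L)\le(M-3)|A|$ for all $A\in\T_{k_0}$. For $i=1,\dots,m$ in turn, make the following choices.
\begin{itemize}
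\item Choose $g_i\notin E_{k_{i-1}}$. Then $g$ and $g_ig$ never lie in the same tile of $\T_{k_{i-1}}$.
\item Choose $k_i>k_{i-1}$ so that in each $A\in\T_{k_i}$, at least $(1-\rho)|A|$ elements $g$ satisfy $g_1g,\dots,g_ig\in A$.
\end{itemize}
Define
\[
f'=f+\sum_{i=1}^m\lambda^i\,\phi\circ g_i,\qquad B=\{|f'|\le\theta\}.
\]
It suffices to show that $\mu(B)\le9\rho$ for each $\mu\in\mathcal K$.

Let $\bar f=\theta\lfloor f/\theta\rfloor$ and $\bar\phi=\theta\lfloor\phi/\theta\rfloor$, and put
\[
y_i=-\lambda^{-i}\Bigl(\bar f+\sum_{j<i}\lambda^j\,\bar\phi\circ g_j\Bigr).
\]
For $x\in B$ and $1\le i\le m$, we have
\begin{equation}\label{Eqn:Guess}
|\phi(g_ix)-y_i(x)|<3\theta\lambda^{-i}+\sum_{j>i}\lambda^{j-i}\|\phi\|_\infty\le\frac14 .
\end{equation}

Let $c=(\1_B,\bar f,\bar\phi,[\phi])$. On a set of $d_A$-diameter less than $\theta/L$, the function $c_A$ takes at most $16^{|A|}$ values. So $H(c_A)\le M|A|$ for all $A\in\T_{k_0}$. Fix a tile $V$ of $\T_{k_m}$, and let $\Sigma_i$ be the sum of $H(c_A)$ over the tiles $A\subset V$ of $\T_{k_i}$. Since $\Sigma_0\le M|V|$ and $\Sigma_m\ge0$, some $i$ satisfies $\Sigma_{i-1}-\Sigma_i\le M|V|/m$. Hence some tile $W$ of $\T_{k_i}$ satisfies
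\begin{equation}\label{Eqn:Drop}
\sum_{A\in\T_{k_{i-1}},\ A\subset W}H(c_A)-H(c_W)\le\frac{M|W|}{m}.
\end{equation}

Call $g\in W$ \emph{good} if $g_ig\in W$ and $g_1g,\dots,g_{i-1}g$ lie in the same tile of $\T_{k_{i-1}}$ as $g$. At least $(1-2\rho)|W|\ge|W|/2$ elements are good. Split $W$ into $V_1$ and $V_2$ by tossing a fair coin for each tile of $\T_{k_{i-1}}$ in $W$. A good $g$ satisfies $g\in V_1$ and $g_ig\in V_2$ with probability $1/4$. So we may fix a splitting for which the set $W'$ of such good elements has $|W'|\ge|W|/8$.

By (\ref{Eqn:Guess}), we obtain a prediction $\xi$ of $\phi$ on $V_2$ by taking
\[
J=\{g_ig:\ g\in W',\ gx\in B\}
\]
and assigning the value $y_i(gx)$ to the site $g_ig$. This prediction is a function of $c_{V_1}$. By (\ref{Eqn:Drop}),
\[
I(\xi;[\phi]_{V_2})\le I(c_{V_1};c_{V_2})=H(c_{V_1})+H(c_{V_2})-H(c_W)\le M|W|/m .
\]
Since $V_2$ is a union of tiles of $\T_k$, inequality (\ref{Eqn:Predict}) gives $|W'|\mu(B)\le(\rho+CM/m)|W|$. Thus $\mu(B)\le8\rho+8CM/m\le9\rho$.
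\end{proof}

\begin{prop}\label{Prop:Thin}
If $\lmdim(X,d)=0$, then $X$ has the thin boundary property.
\end{prop}
\begin{proof}
Intersect the sets $\mathcal O$ over all $\phi\in\mathcal L$, all $k,C\in\N$, and all rational $\rho\in(0,1/4]$. The intersection is dense by Baire's theorem, and its members have thin zero sets by Lemma \ref{Lemma:Unpredictable}. Given an open set $U$ and $x\in U$, choose such an $f$ that is positive at $x$ and negative off $U$. Then $\{f>0\}$ is a neighborhood of $x$ inside $U$ with thin boundary.
\end{proof}

For finite-dimensional spaces, general position suffices, as in \cite{L95}.

\begin{prop}\label{Prop:FinDim}
If $\dim X<\infty$, then $X$ has the thin boundary property.
\end{prop}
\begin{proof}
Let $m=\dim X$. Suppose that $E$ is closed and that $g_0E,\dots,g_mE$ are pairwise disjoint. Any continuous map $E\to\R^{m+1}$ can be perturbed to miss the origin \cite[Chapter VI]{HW}. By Tietze's theorem, the functions $f$ for which $(f\circ g_0,\dots,f\circ g_m)$ has no zero on $E$ therefore form an open dense subset of $C(X)$. Letting $E$ range over the closures of a countable basis, we find that the zero set $B$ of a generic $f$ meets each orbit in at most $m$ points.

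If $\mu$ is ergodic with positive entropy, then almost every $x$ has an infinite orbit. For such $x$, the set $\{g:gx\in B\}$ is a union of at most $m$ left cosets of a subgroup of infinite index, so it has density zero along $(F_n)$. Integrating gives $\mu(B)=0$. We conclude as in Proposition \ref{Prop:Thin}.
\end{proof}

\section{Cutoffs and rounding}\label{Sect:Round}

A \emph{step function} is a finite-valued function on $X$ whose set of discontinuities is thin. Any function of finitely many translates of step functions is a step function. Under the thin boundary property, every $f\in C(X,[0,1])$ is a uniform limit of step functions with values in $[0,1]$.

We will round a continuous function to a step function with little increase in complexity, and then restore continuity with a cutoff. We begin with the cutoff. A neighborhood of a thin set may be visited often, but the next lemma shows that these visits can be made to carry little information.

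\begin{lemma}\label{Lemma:Cutoff}
Let $B$ be thin, $f\in C(X,[0,1])$, and $\delta>0$. Then there is $\beta\in C(X,[0,1])$, equal to $1$ on a neighborhood of $B$, with $w(\beta)+w(\beta f)<\delta$.
\end{lemma}
\begin{proof}
Write $\|\alpha\|_*=w(\alpha)+w(\alpha f)$, and fix $\theta\in(0,1)$ with $7\theta<\delta$. Let $\mathcal D$ be the set of differences $\beta-\alpha$, where $\alpha\le\beta$ are in $C(X,[0,1])$, $\|\alpha\|_*\le3\theta$, and $\beta=1$ near $B$. The set $\mathcal D$ is convex. We claim that for each invariant $\mu$, some member of $\mathcal D$ has $\mu$-integral less than $\theta^2$.

It is enough to find $\alpha\in C(X,[0,1])$ with $\|\alpha\|_*\le3\theta$ and $\int_B(1-\alpha)\,d\mu<\theta^2$. Indeed, we can then take $\beta=\alpha+(1-\alpha)\psi$, where $\psi\in C(X,[0,1])$ equals $1$ near $B$ and vanishes outside a sufficiently small neighborhood of $B$. If $\mu(B)=0$, take $\alpha=0$. Otherwise, let $\mu_0$ be the normalized average of the ergodic components of $\mu$ that have zero entropy. Then $\mu_0$ has zero entropy, and $\mu\le\mu_0$ on $B$.

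Let $a=\theta\lfloor f/\theta\rfloor$, and let $F=F_n$ with $n$ large. Let $\mathcal C$ be the set of values of $a_F$ having $\mu_0$-probability at least $e^{-\theta^2|F|/4}$. Then $|\mathcal C|\le e^{\theta^2|F|/4}$. Since $H(a_F)=o(|F|)$ under $\mu_0$, Markov's inequality gives $\mu_0(a_F\in\mathcal C)>1-\theta^2$.

Let $U$ be the open set of $x$ for which some $y(x)\in\mathcal C$ satisfies $\|f_F(x)-y(x)\|_\infty<\theta$. It contains $\{a_F\in\mathcal C\}$. Choose $\chi\in C(X,[0,1])$ vanishing off $U$ with $\int\chi\,d\mu_0>1-\theta^2$, and set
\[
\alpha=\frac1{|F|}\sum_{g\in F}\chi\circ g^{-1}.
\]
Then $\int_B(1-\alpha)\,d\mu\le\int(1-\chi)\,d\mu_0<\theta^2$. For large $n$, Lemma \ref{Lemma:Width}(4) gives $w(\alpha)\le\theta$.

Now apply Lemma \ref{Lemma:Width}(3) to the map $\Phi=\chi y$, extended by $0$ off $U$, and the set $\mathcal C\cup\{0\}$. For large $n$, the resulting function $v$ has $w(v)\le\theta$. Also $\|v-\alpha f\|_\infty\le\theta$, so $w(\alpha f)\le2\theta$. This proves the claim.

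The invariant measures form a compact convex set, and integration is affine and continuous in each variable. By the minimax theorem \cite{Sion}, a single $\beta-\alpha\in\mathcal D$ has integral at most $4\theta^2$ for every invariant measure. Lemma \ref{Lemma:Width}(1) gives $\|\beta-\alpha\|_*\le4\theta$, and so $\|\beta\|_*\le7\theta$.
\end{proof}

The next lemma selects, in a slowly varying way, one of $K$ options that is rarely forbidden. It uses the lattice structure of the minimizers of a submodular function \cite{Top}. The selection is canonical, so no markers are needed and stabilizers cause no difficulty.

\begin{lemma}\label{Lemma:Select}
Let $c_0,\dots,c_{K-1}:X\to\{0,1\}$ be step functions with $\sum_jc_j\le1$, and let $\theta>0$. Then there is a step function $t:X\to\{0,\dots,K-1\}$ such that $w(t)\le\theta$ and the function $c_t(x)=c_{t(x)}(x)$ satisfies $\oD(c_t)\le2/K$.
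\end{lemma}
\begin{proof}
Choose a finite set $S\ni e$ with $(K+1)(2/|S|)^{1/2}\le\theta$. Choose $k$ so that $\sum_{s\in S}|sA\,\triangle\,A|\le|A|/(2K^2)$ for all $A\in\T_k$. Let $\mathcal A$ be the family of all right translates of tiles of $\T_k$.

For $x\in X$ and finitely supported $\tau:G\to\{0,\dots,K-1\}$, define
\[
\mathcal E_x(\tau)=\sum_{g\in G}\Bigl(c_{\tau(g)}(gx)-c_0(gx)+\sum_{s\in S}|\tau(sg)-\tau(g)|\Bigr).
\]
Then $\mathcal E_x(0)=0$. Writing $\vee$ and $\wedge$ for pointwise maximum and minimum, we have
\begin{equation}\label{Eqn:Submod}
\mathcal E_x(\tau\vee\tau')+\mathcal E_x(\tau\wedge\tau')\le\mathcal E_x(\tau)+\mathcal E_x(\tau'),
\end{equation}
because this holds term by term. So for $A\in\mathcal A$, the minimizers of $\mathcal E_x$ among functions supported in $A$ are closed under $\wedge$. Let $\tau_x^A$ be the smallest one. Since $\tau\wedge\tau_x^A$ is supported in $A$, inequality (\ref{Eqn:Submod}) gives
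\begin{equation}\label{Eqn:Join}
\mathcal E_x(\tau\vee\tau_x^A)\le\mathcal E_x(\tau)\quad\text{for every }\tau .
\end{equation}
Comparing $\tau_x^A$ with the best of the $K$ functions $j\1_A$ gives
\begin{equation}\label{Eqn:Tile}
\mathcal E_x(\tau_x^A)\le\frac{3|A|}{2K}-\sum_{g\in A}c_0(gx).
\end{equation}

Define $t(x)=\max_{A\in\mathcal A}\tau_x^A(e)$. Only finitely many $A\in\mathcal A$ contain $e$, so $t$ is a step function. Since $\tau^A_{gx}(e)=\tau_x^{Ag}(g)$, we have $t(gx)=\max_A\tau_x^A(g)$.

Fix $x$ and $n$, and let $\tau$ be the maximum of the $\tau_x^A$ over all $A\in\mathcal A$ that meet $SF_n$. Then $\tau$ is supported in $E_kSF_n$, and $\tau(g)=t(gx)$ for $g\in SF_n$. Form this maximum by first taking the tiles of $\T_k$ contained in $F_n$, which are disjoint, and then adding the other sets one at a time. By (\ref{Eqn:Submod}) and (\ref{Eqn:Join}), $\mathcal E_x(\tau)$ is at most the sum of $\mathcal E_x(\tau_x^A)$ over those tiles. They cover all but $o(|F_n|)$ elements of $E_kSF_n$. So (\ref{Eqn:Tile}) gives, uniformly in $x$,
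\begin{align*}
\sum_{g\in F_n}\Bigl(c_t(gx)+\sum_{s\in S}|t(sgx)-t(gx)|\Bigr)&\le\mathcal E_x(\tau)+\sum_{g\in E_kSF_n}c_0(gx)\\
&\le\frac{3|F_n|}{2K}+o(|F_n|).
\end{align*}
Thus $\oD(c_t)\le2/K$, and the average $\bar t=|S|^{-1}\sum_{s\in S}t\circ s$ satisfies $\oD(t-\bar t)\le2/(K|S|)$. By parts (1) and (4) of Lemma \ref{Lemma:Width}, $w(t-\bar t)\le(2/|S|)^{1/2}$ and $w(\bar t)\le K(2/|S|)^{1/2}$. Hence $w(t)\le\theta$.
\end{proof}

\begin{lemma}\label{Lemma:Round}
Suppose that $X$ has the thin boundary property, and let $\epsilon,\delta>0$. There is $\eta=\eta(\epsilon,\delta)\in(0,\epsilon)$ with the following property. For every $f\in C(X,[0,1])$ there is a step function $u:X\to[0,1]$ with $\|u-f\|_\infty\le2\epsilon$ and $h(u,0)\le h(f,\eta)+\delta$.
\end{lemma}
\begin{proof}
Choose $K\ge10$ with $\Delta(5/K,1+K/\epsilon)<\delta/2$. Put $r=\epsilon/(2K)$ and $\eta=r/(2K)$. Given $f$, choose a step function $\tilde f:X\to[0,1]$ with $\|\tilde f-f\|_\infty\le\eta$.

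For $0\le j<K$, consider the grid $\epsilon(\Z+j/K)$. Let $Q_j(y)$ be the result of rounding $y$ down to this grid and then taking the positive part. Let $c_j(x)=1$ if $\tilde f(x)$ is at distance less than $r$ from this grid, and $c_j(x)=0$ otherwise. Then $\sum_jc_j\le1$. By Lemma \ref{Lemma:Select} and Lemma \ref{Lemma:Width}(2), there is a step function $t$ with $\oD(c_t)\le2/K$ and $h(t,1/(2K))<\delta/2$. Define
\[
u(x)=Q_{t(x)}(\tilde f(x)).
\]
This step function takes at most $1+K/\epsilon$ values, and $\|u-f\|_\infty\le\epsilon+\eta\le2\epsilon$.

Let $n$ be large. Suppose that $y$ is within $\eta$ of $f_{F_n}(x)$ and that $z$ is within $1/(2K)$ of $t_{F_n}(x)$, in the norm $\|\cdot\|_{F_n}$. Among the sites $g\in F_n$, a proportion at most $1/K$ have $|y_g-\tilde f(gx)|\ge r$, a proportion at most $1/K$ have $|z_g-t(gx)|\ge1/2$, and a proportion at most $3/K$ have $c_t(gx)=1$. At every other site, $u(gx)=Q_j(y_g)$, where $j$ is the integer nearest to $z_g$. Thus $y$ and $z$ determine $u_{F_n}(x)$ up to $5|F_n|/K$ errors, and
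\[
h(u,0)\le h(f,\eta)+h(t,1/(2K))+\Delta(5/K,1+K/\epsilon)\le h(f,\eta)+\delta. \qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{Thm:Finite} and \ref{Thm:Equiv}}\label{Sect:Main}

The following proposition carries a bound on complexity from one scale to an arbitrarily fine scale. Iterating it replaces the Cantor staircase construction used with small boundaries in \cite{SW,L95}.

\begin{prop}\label{Prop:Step}
Suppose that $X$ has the thin boundary property. Let $\epsilon,\delta>0$ and $\eta=\eta(\epsilon,\delta)$. For every $f\in C(X,[0,1])$ and every $\eta'>0$, there is $f'\in C(X,[0,1])$ with
\[
\|f'-f\|_\infty\le2\epsilon\quad\text{and}\quad h(f',\eta')\le h(f,\eta)+2\delta .
\]
\end{prop}
\begin{proof}
Take $u$ from Lemma \ref{Lemma:Round}, and let $B$ be its set of discontinuities. By Lemma \ref{Lemma:Cutoff} and Lemma \ref{Lemma:Width}(2), there is $\beta\in C(X,[0,1])$, equal to $1$ near $B$, with $h(\beta,\eta'/2)+h(\beta f,\eta'/2)<\delta$. The function $f'=(1-\beta)u+\beta f$ is continuous and within $2\epsilon$ of $f$. The word $u_F(x)$, together with approximations of $\beta_F(x)$ and $(\beta f)_F(x)$ to within $\eta'/2$, determines $f'_F(x)$ to within $\eta'$. Hence $h(f',\eta')\le h(u,0)+\delta$.
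\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Equiv}]
Proposition \ref{Prop:Thin} shows that (a) implies (b).

Assume (b), and let $x_1\ne x_2$ and $c>0$. For $n\ge0$, put $\epsilon_n=2^{-n-4}$, $\delta_n=2^{-n-3}c$, and $\eta_n=\eta(\epsilon_n,\delta_n)$. Choose $f\in C(X,[0,1])$ with $f(x_1)=1$ and $f(x_2)=0$. Apply Lemma \ref{Lemma:Cutoff} to the thin set $\{x_1\}$ and use Lemma \ref{Lemma:Width}(2). This gives $f_0=\beta f$ with $f_0(x_1)=1$, $f_0(x_2)=0$, and $h(f_0,\eta_0)\le c/2$.

By Proposition \ref{Prop:Step}, there are continuous functions $f_n$ with
\[
\|f_{n+1}-f_n\|_\infty\le2\epsilon_n,\qquad h(f_{n+1},\eta_{n+1})\le h(f_n,\eta_n)+2\delta_n .
\]
They converge uniformly to a function $f_\infty$ within $1/4$ of $f_0$, so $f_\infty(x_1)\neq f_\infty(x_2)$. For every $n$,
\[
h\bigl(f_\infty,\ \eta_n+\|f_\infty-f_n\|_\infty\bigr)\le h(f_n,\eta_n)\le c .
\]
The scales on the left tend to $0$, so Lemma \ref{Lemma:Xf} gives $h(X_{f_\infty})\le c$. This proves (c).

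Assume (c). Let $\pi:X\to Y$ be a factor map and let $\epsilon>0$. The complement of the diagonal in $X\times X$ is Lindel\"of, so countably many factor maps $\varphi_1,\varphi_2,\dots$ onto systems of entropy less than $\epsilon$ separate the points of $X$. Let $Z_n$ be the image of $(\pi,\varphi_1,\dots,\varphi_n)$. These are intermediate factors, and
\begin{equation}\label{Eqn:Chain}
Z_0=Y,\qquad h(Z_{n+1})\le h(Z_n)+\epsilon,\qquad X\cong\varprojlim Z_n .
\end{equation}
Taking $Y$ to be a point gives (d).

That (d) implies (a) is known; see \cite[Proposition A.1]{BS} for $G=\Z$. The argument is short. Let $X=\varprojlim X_n$ with $h(X_n)<\infty$, and let $d_n\le1$ be a metric on $X_n$. Choose numbers $a_n$ decreasing to $0$ with $\log(1/a_{n+1})\ge n\,h(X_n)$, and let $d=\max_na_nd_n$. Then $h(X,d,2a_{n+1})\le h(X_n)$, and so $\lmdim(X,d)=0$.

For the final assertion we follow the inverse limit argument of \cite{L95,MP}. Let $h(Y)\le r<h(X)$; the value $r=h(X)$ is attained by $X$ itself. In (\ref{Eqn:Chain}) we have $h(Z_n)\to h(X)$, so the last $Z_n$ with $h(Z_n)\le r$ has entropy in $[r-\epsilon,r]$. Apply this repeatedly, with $\epsilon=1/j$ at step $j$ and with the previous factor in place of $Y$. We obtain an increasing sequence of intermediate factors whose entropies tend to $r$. Their inverse limit is an intermediate factor of entropy $r$.
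\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Finite}]
If $h(X)<\infty$, then every compatible metric satisfies condition (a) of Theorem \ref{Thm:Equiv}.
\end{proof}

\section{Genus}\label{Sect:Genus}

To prove Theorem \ref{Thm:Example}, we will force infinite entropy through the equivariant topology of sets of periodic points. Invariants of this kind were used by Tsukamoto, Tsutaya, and Yoshinaga \cite{TTY} and by Shi \cite{Shi} to obstruct the marker property.

In this section, $p>40$ is prime, $\Z_p=\Z/p\Z$, and $P$ is a metrizable space with a free action of $\Z_p$ generated by $\tau$. The \emph{genus} $\gen(P)$ is the least number of invariant open sets that cover $P$, each admitting a continuous equivariant map to $\Z_p$. Genus is subadditive over invariant open covers, and an equivariant map $P\to P'$ gives $\gen(P)\le\gen(P')$. A circle with a free rotation action has genus at most $2$. By the Borsuk--Ulam theorem for $\Z_p$, every free action on the sphere $S^n$ has genus at least $n+1$; see \cite[Chapter 6]{Mat}. The next lemma is standard.

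\begin{lemma}\label{Lemma:Genus}
\begin{enumerate}
\item If $P$ has a finite cover by invariant open sets of genus at most $b$, and no point lies in more than $m$ of them, then $\gen(P)\le bm$.
\item If an open set meets every orbit in at least one and at most $m<p$ points, then $\gen(P)\le m$.
\item If $P$ is compact and a closed set $R$ meets every orbit in at most $m<p$ points, then some compact invariant $P'\subset P\setminus R$ has $\gen(P')\ge\gen(P)-m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $P$ is covered by finitely many sets $\{\psi_i>0\}$, with $\psi_i\ge0$ continuous and no point in more than $m$ of them. For an index set $J$ with $1\le|J|\le m$, let $O_J$ be the open set on which each $\psi_i$ with $i\in J$ is positive and exceeds each $\psi_j$ with $j\notin J$. These sets cover $P$, and those with a given value of $|J|$ are disjoint. For (1), take the $\psi_i$ to be invariant. For (2), take $\psi_i=\psi\circ\tau^i$, and note that $\Z_p$ freely permutes its subsets of any given size between $1$ and $p-1$.

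For (3), compactness gives an open set $U\supset R$ that meets every orbit in at most $m$ points. Choose an open $U'$ with $R\subset U'\subset\overline{U'}\subset U$, and let $P'=P\setminus\bigcup_i\tau^iU'$. Then $P$ is covered by the interior of $P'$ and by $\bigcup_i\tau^iU$. The latter has genus at most $m$ by (2).
\end{proof}

Let $\tau$ act on $\R^{\Z_p}$ by $(\tau s)_j=s_{j+1}$. Put $\ell=\lceil p/4\rceil$, and let $P_*$ be the set of $s\in[0,1]^{\Z_p}$ having at least $\ell$ coordinates equal to $0$ and at least $\ell$ equal to $1$. This is a subcomplex of the cube of dimension less than $p$, and the action on it is free.

\begin{lemma}\label{Lemma:Pstar}
We have $\gen(P_*)\ge p/2-1$.
\end{lemma}
\begin{proof}
The sphere of unit vectors $v\in\R^{\Z_p}$ with sum zero has genus at least $p-1$. Let $m_1(v)\le m_2(v)$ be the $\ell$th smallest and the $\ell$th largest coordinates of $v$. The sphere is covered by the invariant open sets $\{m_1<m_2\}$, $\{\min v<m_1\}$, and $\{\max v>m_2\}$. The first maps equivariantly to $P_*$, by truncating the numbers $(v_j-m_1)/(m_2-m_1)$ to $[0,1]$. The other two have genus at most $\ell-1<p/4$, by Lemma \ref{Lemma:Genus}(2) applied to $\{v_0<m_1\}$ and $\{v_0>m_2\}$.
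\end{proof}

Large genus forces large covering numbers. To see this, we apply the random threshold argument of \cite[Theorem 4.2]{LW} to the moduli of Fourier coefficients.

\begin{lemma}\label{Lemma:Covering}
Let $P$ be compact with $\gen(P)\ge p/4$. Let $y:P\to\R^{\Z_p}$ be continuous and equivariant, and suppose that each $y(s)$ has at least $\ell$ coordinates that are at most $1/4$ and at least $\ell$ that are at least $3/4$. If $0<r<1/60$, then any cover of $y(P)$ by sets of diameter at most $r$ in the supremum norm has at least $2^{-p}(60r)^{-p/20}$ members.
\end{lemma}
\begin{proof}
For $1\le k<p$, let $\hat y_k=p^{-1/2}\sum_jy_je^{-2\pi ijk/p}$. By Parseval's identity, $\sum_k|\hat y_k|^2$ is the sum of the squared deviations of the $y_j$ from their mean, which is at least $\ell/8\ge p/32$. So at every point of $P$, some $k$ has $|\hat y_k|>1/6$. The set $\{\hat y_k\ne0\}$ maps equivariantly to a circle by $\hat y_k/|\hat y_k|$, so it has genus at most $2$.

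We claim that for each $t\in(0,1/6)^{p-1}$, there is a point of $P$ at which $|\hat y_k|=t_k$ for at least $p/10$ values of $k$. Suppose not. By compactness, there is a positive $\theta<\min_kt_k$ such that each point lies in fewer than $p/10$ of the invariant open sets $\{\,||\hat y_k|-t_k|<\theta\}$. Each of these has genus at most $2$. The rest of $P$ lies in the open set on which $|\hat y_k|\ne t_k$ for all $k$. That set splits into disjoint invariant open pieces according to the least $k$ with $|\hat y_k|>t_k$, so it also has genus at most $2$. Lemma \ref{Lemma:Genus}(1) gives $\gen(P)\le2(p/10+1)<p/4$, a contradiction.

Now choose one vector from each member of the cover. If $\|y-y'\|_\infty\le r$, then $|\hat y_k-\hat y'_k|>5r$ for at most $p/25$ values of $k$. So for every $t$, some chosen vector $y'$ satisfies $||\hat y'_k|-t_k|\le5r$ for at least $p/20$ values of $k$. For fixed $y'$ and uniformly random $t$, this event has probability at most $2^p(60r)^{p/20}$. The lemma follows from the union bound.
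\end{proof}

\section{Proof of Theorem \ref{Thm:Example}}\label{Sect:Example}

We start from $[0,1]^\Z$ and repeatedly add a coordinate that records the approximate position of a long orbit segment in a complex of comparatively low dimension. This drives the mean dimension to zero, while each step costs only a little genus. We write $T$ for the shift.

\subsection{The construction}
Let $K_0=[0,1]$ and $X_0=K_0^\Z$, and let $o_0$ be the zero sequence. Suppose that we have defined metric spaces $K_0,\dots,K_{k-1}$, a closed invariant set $X_{k-1}\subset(K_0\times\dots\times K_{k-1})^\Z$, and a fixed point $o_{k-1}\in X_{k-1}$. Put
\[
q_k=2^{k+3},\qquad N_k=kq_k .
\]
Choose a finite open cover $\mathcal U_k$ of $(K_0\times\dots\times K_{k-1})^{[-N_k,N_k]}$ by sets of diameter at most $1/k$ in the maximum metric. Let $K_k$ be the set of probability vectors on $\mathcal U_k$ with at most $q_k+1$ nonzero entries. This is a simplicial complex of dimension at most $q_k$.

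For $x\in X_{k-1}$, write $x\langle j\rangle=(x_{j+i})_{|i|\le N_k}$. Say that $a\in K_k$ \emph{fits} a word if that word lies in $\overline U$ whenever $a(U)>0$. Define
\[
X_k=\bigl\{(x,a)\in X_{k-1}\times K_k^\Z:\ a_j\text{ fits }x\langle j\rangle\text{ for all }j\bigr\}.
\]
This set is closed and invariant, and it projects onto $X_{k-1}$. Membership in $X_k$ is decided by windows of length $2N_k+1$. Let $o_k\in X_k$ be a fixed point above $o_{k-1}$. Finally, let $X=\varprojlim X_k$ and $o=(o_k)_k$. The system $X$ is nontrivial, since it factors onto $X_0$.

\begin{lemma}\label{Lemma:Mdim}
We have $\mdim(X)=0$.
\end{lemma}
\begin{proof}
If two points of $X$ have the same $K_k$-coordinate at time $0$, then their coordinates in $K_0,\dots,K_{k-1}$ are within $1/k$ at all times in $[-N_k,N_k]$. So for any compatible metric $d$, any $r>0$, and all large $k$, this coordinate has fibers of $d_{[0,N_k/2]}$-diameter less than $r$. Thus $\mathrm{Widim}_r(X,d_{[0,N_k/2]})\le q_k$, and $q_k/N_k\to0$.
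\end{proof}

\subsection{Paths and lifts}

\begin{lemma}\label{Lemma:Path}
Let $x\in X_k$ and $n\in\N$. There is a path $\gamma:[0,1]\to X_k$ such that $\gamma(0)=o_k$, the point $\gamma(1)$ agrees with $x$ on $[-n,n]$, and all the points $\gamma(s)$ agree with $o_k$ outside one finite interval.
\end{lemma}
\begin{proof}
This is clear for $k=0$. For $k\ge1$, write $x=(x',a)$, and let $\gamma'$ be a path given by the lemma for $x'$ and $n+N_k$. For all but finitely many $j$, we have $|j|>n$ and the word $\gamma'(s)\langle j\rangle$ does not depend on $s$. At those $j$, we keep the $K_k$-coordinate equal to that of $o_k$.

Divide $[0,1]$ into closed intervals on each of which, for every remaining $j$, the word $\gamma'(s)\langle j\rangle$ stays in one member of $\mathcal U_k$. On that interval, use the corresponding vertex of $K_k$ as the $j$th coordinate. The vectors that fit a given word form the $q_k$-skeleton of a simplex, which is path connected. So we may pause $\gamma'$ at each division point and move between consecutive vertices. Pausing at $0$ and at $1$ in the same way gives the required endpoints.
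\end{proof}

\begin{lemma}\label{Lemma:Lift}
Let $k,L\in\N$, let $P\subset P_*$ be compact and invariant, and let $\Gamma:P\to X_{k-1}$ be continuous with $\Gamma\tau=T^L\Gamma$. Then there are a compact invariant set $P'\subset P$ with $\gen(P')\ge\gen(P)-p/q_k$ and a continuous lift $\Gamma':P'\to X_k$ of $\Gamma|_{P'}$ with $\Gamma'\tau=T^L\Gamma'$. If $q_k\ge p$, we may take $P'=P$.
\end{lemma}
\begin{proof}
For $0\le l<L$ and $U\in\mathcal U_k$, let
\[
O_{l,U}=(P_*\setminus P)\cup\{s\in P:\Gamma(s)\langle l\rangle\in U\}.
\]
For each $l$, these sets form an open cover of $P_*$. Choose continuous functions $\psi_{l,U}$ on $P_*$ such that $\psi_{l,U}<0$ off $O_{l,U}$ and $\max_U\psi_{l,U}>0$ everywhere. These conditions persist under small uniform perturbations.

Take a very fine invariant triangulation of $P_*$, in which the $p$ translates of each simplex are pairwise disjoint. For $0\le c\le q_k$, choose close approximations $\psi_{l,U,c}$ of $\psi_{l,U}$ that are affine on each simplex. We choose them so that all of their values at all of the vertices are algebraically independent. On a simplex of dimension $m$, any $m+1$ of the functions $\psi_{l,U,c}\circ\tau^i$, with $i\in\Z_p$, then have a nonsingular matrix of vertex values, and so they have no common zero. Hence fewer than $p$ of these functions vanish at any one point.

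Let $\omega_{l,c}=\prod_U|\psi_{l,U,c}|$. Let $R$ be the closed set of $s\in P$ for which there is an $l$ with $\omega_{l,c}(s)=0$ for all $c$. Each $i$ with $\tau^is\in R$ accounts for at least $q_k+1$ functions vanishing at $s$. So $R$ meets each orbit in fewer than $p/q_k$ points. Take $P'$ from Lemma \ref{Lemma:Genus}(3), or take $P'=P$ if $q_k\ge p$, since $R$ is then empty.

Order $\mathcal U_k$, and let $e_{l,c}(s)$ be the vertex of $K_k$ given by the first $U$ with $\psi_{l,U,c}(s)>0$. This vertex is locally constant where $\omega_{l,c}\ne0$. Therefore
\[
a_l(s)=\frac{\sum_c\omega_{l,c}(s)\,e_{l,c}(s)}{\sum_c\omega_{l,c}(s)}
\]
defines a continuous map $P'\to K_k$, and $a_l(s)$ fits $\Gamma(s)\langle l\rangle$. Put $a_{l+jL}(s)=a_l(\tau^js)$ for $j\in\Z$, and let $\Gamma'=(\Gamma,a)$.
\end{proof}

\subsection{Factors of $X$}

\begin{proof}[Proof of Theorem \ref{Thm:Example}]
By Lemma \ref{Lemma:Mdim}, it remains to consider a factor map $\varphi:X\to Z$ with $Z$ nontrivial, and a compatible metric $d$ on $Z$. Choose $x^*\in X$ with $\Lambda=d(\varphi(x^*),\varphi(o))>0$, and let $f(x)=d(\varphi(x),\varphi(o))/\Lambda$. There are $k,n\in\N$ such that $|f(x)-f(x')|\le1/4$ whenever the projections of $x$ and $x'$ to $X_k$ agree on $[-n,n]$.

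Apply Lemma \ref{Lemma:Path} to the projection of $x^*$ to $X_k$. We obtain a path $\gamma$ whose points agree with $o_k$ outside $[-b,b]$, for some $b\ge n$. Put $L=2b+2N_k+2$.

Let $p>40$ be any prime. For $s\in P_*$, let $\Gamma_k(s)$ be the sequence that carries the word $\gamma(s_j)|_{[-b,b]}$ on $jL+[-b,b]$ for every $j\in\Z$, and that agrees with $o_k$ elsewhere. A window of length $2N_k+1$ meets at most one of these blocks, so $\Gamma_k(s)\in X_k$. Also $\Gamma_k\tau=T^L\Gamma_k$.

Apply Lemma \ref{Lemma:Lift} successively at levels $k+1,k+2,\dots$. The domain stops shrinking after finitely many steps. We obtain a compact invariant set $P\subset P_*$ and a continuous lift $\Gamma:P\to X$ of $\Gamma_k|_P$ with $\Gamma\tau=T^L\Gamma$. By Lemma \ref{Lemma:Pstar},
\[
\gen(P)\ge\frac p2-1-\sum_{i\ge1}\frac{p}{q_i}=\frac{3p}{8}-1\ge\frac p4 .
\]

Define $y(s)=(f(T^{jL}\Gamma(s)))_{j\in\Z_p}$. Then $y(s)_j\le1/4$ when $s_j=0$, and $y(s)_j\ge3/4$ when $s_j=1$. So Lemma \ref{Lemma:Covering} applies. A cover of $Z$ by sets of $d_{[0,pL)}$-diameter less than $\Lambda r$ induces a cover of $y(P)$ by sets of diameter at most $r$. For $0<r<1/60$, it follows that
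\[
N(Z,d_{[0,pL)},\Lambda r)\ge2^{-p}(60r)^{-p/20}.
\]
The number $L$ does not depend on $p$ or $r$. Letting $p\to\infty$ gives
\[
h(Z,d,\Lambda r)\ge\frac1L\Bigl(\frac1{20}\log\frac1{60r}-\log2\Bigr).
\]
Hence $\lmdim(Z,d)\ge1/(20L)>0$, and in particular $h(Z)=\infty$.
\end{proof}

\end{document}
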